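# Hyperbolic groups and limit groups have finite complete rewriting systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every word-hyperbolic group has a finite complete rewriting system. The same holds for every finitely generated group that is hyperbolic relative to torsion-free subgroups having such systems, and in particular for every limit group. This answers two problems listed by Diekert, Duncan and Miasnikov. For virtually torsion-free groups that are hyperbolic relative to proper subgroups with finite complete rewriting systems, we also show that every finite-index subgroup has such a system.

## 1. Introduction

A *finite complete rewriting system* (FCRS) for a group is a finite monoid presentation whose relations, read from left to right, form a terminating and confluent rewriting system.

Wong and Wong [WW] proved that having an FCRS passes to subsemigroups with finite complement. For groups, the analogous question about finite-index subgroups is open. Groves and Smith [GS] showed that the property passes to finite-index overgroups. Pride and Wang [PW] showed that a finite-index subgroup $H$ of a group with an FCRS *stably* has one, meaning that $H*F_m$ has an FCRS for some $m\ge0$.

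The basic existence questions have also remained open. Gray and Linton [GL, §1] list four key problems in the area, two of which are the following.

1. Does every hyperbolic group have an FCRS? [DDM, Problem 2.6]
2. Does every limit group (finitely generated fully residually free group) have an FCRS? [DDM, Problem 2.7]

**Previous results.** Dehn's algorithm gives a finite system for a hyperbolic group, but in general it is confluent only on words representing the identity. Shortlex normal forms give a complete system, but in general an infinite one. Finite complete systems were known for surface groups [LC, He] and for closed hyperbolic 3-manifold groups ([HS] together with [Ag]).

The strongest previous results are those of Gray and Linton [GL]. They cover finitely generated virtually free-by-cyclic groups, hence locally quasiconvex hyperbolic virtually compact special groups and limit groups not containing $\mathbb Z^3$. For groups hyperbolic relative to abelian subgroups, the weaker property of autostackability was known [BHS].

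**New results.** We answer both questions.

**Theorem A.** *Every hyperbolic group has a finite complete rewriting system. It can be chosen so that each rule replaces two letters by at most three, and the irreducible words are uniform quasigeodesics.*

No hypothesis on torsion, residual finiteness or splittings is needed. In particular, the theorem covers hyperbolic groups with property (T).

**Theorem B.** *Let $G$ be a finitely generated group that is hyperbolic relative to proper torsion-free subgroups $P_1,\dots,P_k$. If each $P_i$ stably has an FCRS, then $G$ has an FCRS.*

**Corollary C.** *The following groups have an FCRS.*

1. *All limit groups.*
2. *Fundamental groups of complete finite-volume manifolds of pinched negative curvature, and all lattices in $SO(n,1)$, $SU(n,1)$, $Sp(n,1)$ and $F_4^{-20}$.*
3. *Every group commensurable with $G$, where $G$ is finitely generated, virtually torsion-free, and hyperbolic relative to finitely many proper subgroups that have an FCRS.*

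Part 3 settles the finite-index question for this class. We do not settle it for arbitrary groups.

**The idea.** By Cannon's finiteness of cone types [Ca], the distance from a remote base point, measured beyond a vertex $x$, equals up to a constant the distance from a *virtual root* close to $x$. Our normal forms leave the geodesic and pass through these virtual roots. A rule applied in the middle of a word then computes the same thing as a rule that knows the entire prefix. This gives uniqueness of irreducible words. Termination is proved geometrically: an infinite derivation would contract onto a geodesic and then become stationary.

Sections 2–4 give a self-contained proof of Theorem A. Sections 5 and 6 treat the relative case.

## 2. Parent systems

Let $V$ be the vertex set of a connected graph, with path metric $d$. All points below are vertices. We write $B(x,n)$ for a closed ball and $[a,b]$ for a geodesic. The Gromov product
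$$(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big)$$
is 1-Lipschitz in each of its three variables.

A *parent system* is a family of maps $\pi_g:V\to V$, for $g\in V$, such that $\pi_g(g)=g$, $d(g,\pi_g(y))<d(g,y)$ for $y\ne g$, and:

* **(P1)** If $a=\pi_g(y)$, then $\pi_a(y)=a$.
* **(P2)** If $a=\pi_g(b)$ and $b=\pi_a(c)\neq a$, then $\pi_g(c)=b$.

A *step* is a pair $(a,b)$ with $\pi_a(b)=a$. A *chain* is a sequence $(y_0,\dots,y_n)$, $n\ge1$, whose consecutive pairs are steps. Put
$$N(g,y)=(\pi_g^n(y),\dots,\pi_g(y),y),$$
where $n\geq1$ is least with $\pi_g^n(y)=g$. By (P1) this is a chain.

A *move* replaces three consecutive entries $(a,b,c)$ of a chain by $N(a,c)$, provided $N(a,c)\ne(a,b,c)$. A chain admitting no move is *irreducible*.

**Lemma 2.1.** *An irreducible chain from $g$ to $y$ equals $N(g,y)$.*

*Proof.* Let the chain be $(y_0,\dots,y_n)$. Irreducibility gives $y_i=\pi_{y_{i-1}}(y_{i+1})\ne y_{i-1}$ for $0<i<n$. Starting from $y_0=\pi_g(y_1)$, induction using (P2) gives $y_i=\pi_g(y_{i+1})$ for all $i<n$. No $y_i$ with $0<i<n$ equals $g$, since that would force $y_{i-1}=y_i$. ∎

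### A termination criterion

Given $p,q\in V$, possibly equal, we always write
$$t(z)=d(p,z),\qquad f(z)=(p|q)_z .$$
A *corridor* for $(p,q)$ is a bounded set $Y$ containing $p$ and $q$ for which the following hold.

* **(T1)** If $v=\pi_a(c)\ne a$ and $v\notin Y$, then some $e\in\{a,c\}\setminus Y$ has $f(e)>f(v)$.
* **(T2)** If $a,c\in Y$ and $v=\pi_a(c)\neq a$, then $t(v)$ lies strictly between $t(a)$ and $t(c)$.
* **(T3)** If $b,c\in Y$, $a=\pi_p(b)$ and $t(a)<t(c)$, then $\pi_a(c)\in\{a,\pi_p(c)\}$.
* **(T4)** If $N(p,q)=(y_0,\dots,y_n)$ and $j\ge i+2$, then $(y_i,y_j)$ is not a step.

By (T1), $a,c\in Y$ implies $\pi_a(c)\in Y$. In particular $N(p,q)$ lies in $Y$.

**Proposition 2.2.** *If every pair $(p,q)$ has a corridor, then there is no infinite sequence of moves.*

*Proof.* Regard the entries of a chain as tokens, each with a fixed position in $V$. A move deletes one interior token and then makes finitely many *insertions*. An insertion puts a new token at $\pi_a(c)\neq a$ between two adjacent tokens at $a$ and $c$.

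Suppose that some chain is *divergent*, meaning that it starts an infinite sequence of moves. As in the usual minimal-counterexample arguments of rewriting theory, choose one with no divergent proper consecutive subchain. In an infinite sequence of moves from it, each original interior token is eventually deleted. Otherwise that token would split the moves into two independent sequences, one of them infinite.

Follow the sequence until all the original interior tokens have been deleted. Then discard tokens from the ends to obtain a minimal divergent subchain, and repeat. This produces a process containing infinitely many moves.

Call a token *permanent* if it is never deleted or discarded, and *transient* otherwise. A permanent token is an end token at the start of every round after its creation, so there are at most two. After omitting an initial part of the process, the permanent tokens are present, and are end tokens, throughout. If there are two, let $p$ and $q$ be the left and right positions. If there is one, let $p=q$ be its position. If there are none, choose $p=q$ arbitrarily. Let $Y$ be a corridor for $(p,q)$.

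We use the following principle five times.

> *Descent.* Give each token a fixed weight in $\frac12\mathbb Z$, with the weights bounded below. Suppose that at each moment some transient tokens are marked. Suppose also that a token can become marked, or be created marked, only if a marked token of larger weight is present just beforehand. Then eventually no token is marked.

Indeed, if $W$ is the largest marked weight at some moment, then no token of weight at least $W$ becomes marked later. The finitely many marked tokens of weight $W$ eventually disappear. So the maximum keeps decreasing until no marks remain.

After each of the following steps we omit a further initial part of the process.

*Step 1.* Mark the tokens outside $Y$, with weight $f$. By (T1) and descent, eventually all tokens lie in $Y$.

*Step 2.* Suppose $p=q$. Mark all transient tokens, with weight $t$. By (T2), an inserted token has a neighbour of larger weight. That neighbour is transient, because permanent tokens have weight $0$. So eventually there are no transient tokens and no moves, a contradiction.

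Thus $p\ne q$, both ends are permanent, and nothing more is discarded. Eventually every interior token has been inserted between tokens in $Y$, so it has $t>0$ by (T2).

*Step 3.* Mark an interior token $a$ if its right neighbour $c$ has $t(c)\le t(a)$. Use weight $t$.

Deleting $b$ from $(a,b,c)$ newly marks $a$ only if $t(c)\le t(a)<t(b)$. In that case $b$ was marked and heavier. Inserting $v$ between $a$ and $c$ marks nothing if $t(a)<t(v)<t(c)$. If instead $t(a)>t(v)>t(c)$, then $a$ is interior, already marked, and heavier than $v$. Hence eventually $t$ is strictly increasing from left to right.

*Step 4.* Mark the interior tokens outside $\pi_p(Y)$, with weight $-t$. Note that $p\in\pi_p(Y)$. Suppose $v$ is inserted between $a$ and $c$. Either $a$ is marked and heavier than $v$, or (T3) gives $v=\pi_p(c)\in\pi_p(Y)$. So eventually nothing is marked. From then on, every token inserted immediately before a token $c$ is at $\pi_p(c)$.

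*Step 5.* Mark the tokens whose positions do not occur in $N(p,q)$, with weight $t$. By Step 4, a marked token can only be inserted before a heavier marked token. So eventually the chain is a subsequence of $N(p,q)=(y_0,\dots,y_n)$.

By (T4), the chain then equals $N(p,q)$. But (T3) and (T4) give $\pi_{y_i}(y_{i+2})=y_{i+1}$, so this chain is irreducible. This is a contradiction. ∎

### From chains to words

**Proposition 2.3.** *Let $G$ act transitively on $V$, with $P=\operatorname{Stab}(o)$, and suppose that no nontrivial element fixes two distinct vertices. Let $\pi$ be a $G$-equivariant parent system with no infinite sequence of moves. Suppose there are finitely many orbits of steps, and finitely many orbits of reducible chains $(a,b,c)$ with $a\ne b\ne c$. If $P$ has an FCRS, then so does $G$.*

*Proof.* Call a chain *strict* if consecutive entries differ, and also regard a single vertex as a strict chain. Put $N'(a,c)=N(a,c)$ for $a\neq c$, and $N'(a,a)=(a)$.

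Moves on strict chains that use $N'$ also terminate. Indeed, $(a,b,a)\to(a)$ is the old move $(a,b,a)\to(a,a)$ followed by an old move deleting the repetition. The only exception is when $(a,b,a)$ is the whole chain, and then the process ends.

Let $(A,R)$ be an FCRS for $P$. Choose a finite set $\Sigma\subset G$ such that the pairs $(o,so)$, $s\in\Sigma$, represent each orbit of steps with distinct endpoints exactly once. A word
$$w=u_0s_1u_1\cdots s_nu_n\qquad(u_i\in A^*,\ s_i\in\Sigma)$$
over $A\sqcup\Sigma$ determines its value $g\in G$ and the strict chain
$$(o,\ u_0s_1o,\ u_0s_1u_1s_2o,\ \dots,\ go).$$
Conversely, an element $g$ together with a strict chain from $o$ to $go$ arises from some word. Since stabilizers of pairs of distinct vertices are trivial, these data determine, from left to right, the letters $s_i$ and the values of the $u_i$ in $P$.

Take the rules of $R$, together with one rule for each word $sus'$ such that $s,s'\in\Sigma$, the word $u\in A^*$ is $R$-irreducible, and the chain $(o,so,sus'o)$ is reducible. This rule replaces $sus'$ by a word with the same value and with chain $N'(o,sus'o)$. Different left sides give different orbits of reducible chains, so there are finitely many rules.

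Rules of $R$ preserve the chain of a word, and every other rule performs a move on it. Hence the system terminates. By Lemma 2.1, an irreducible word of value $g$ has chain $N'(o,go)$. Its subwords $u_i$ are $R$-irreducible, so it is determined by $g$. Thus every element has exactly one irreducible representative, and the system is a complete presentation of $G$. ∎

## 3. Virtual roots in hyperbolic graphs

From now on the graph is hyperbolic. Fix an integer $\delta\ge1$ with
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta \tag{1}$$
for all vertices, and put $r=3\delta+1$. A standard consequence of (1) is
$$(a|b)_x\le d(x,[a,b])\le (a|b)_x+2\delta+1. \tag{2}$$

Say that $a$ and $g$ *agree on* $W\subset V$ if $d(g,\cdot)-d(a,\cdot)$ is constant on $W$. Define
$$\operatorname{Cone}(g,x)=\{y: d(g,y)=d(g,x)+d(x,y)\}.$$
The *shadow* $\operatorname{Sh}(g,x)$ consists of those $z$ for which some $y\in\operatorname{Cone}(g,x)$ satisfies $d(y,z)\le1$ or $(y|z)_x\ge r$. In either case $(g|z)_x\le\delta$, so
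$$d(x,[g,z])\le r\qquad\text{for } z\in \operatorname{Sh}(g,x). \tag{3}$$
A *gate* for $(g,x)$ is a set that contains $x$ and meets every geodesic from $g$ to a vertex of $\operatorname{Sh}(g,x)$. By (3), $B(x,r)$ is a gate.

The next lemma is a form of Cannon's argument.

**Lemma 3.1.** *If $a$ and $g$ agree on a common gate for $(a,x)$ and $(g,x)$, then $\operatorname{Cone}(a,x)=\operatorname{Cone}(g,x)$, and $a$ and $g$ agree on $\operatorname{Sh}(g,x)$.*

*Proof.* Put $\lambda=d(g,x)-d(a,x)$. Passing through the gate gives $d(g,z)\le d(a,z)+\lambda$ on $\operatorname{Sh}(a,x)$, and the reverse inequality on $\operatorname{Sh}(g,x)$. It therefore suffices to show that the cones are equal.

Let $y\in\operatorname{Cone}(g,x)\setminus\{x\}$. By induction on $d(x,y)$, the vertex preceding $y$ on $[x,y]$ lies in $\operatorname{Cone}(a,x)$. Hence $y\in\operatorname{Sh}(a,x)$, and
$$d(a,y)\ge d(g,y)-\lambda=d(a,x)+d(x,y).$$
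So $y\in\operatorname{Cone}(a,x)$. The other inclusion is symmetric. ∎

A *system of virtual roots*, with integer constant $\ell\ge r$, assigns to each pair $g\ne x$ a vertex $\rho_g(x)$ such that:

* **(R1)** If $g$ and $g'$ agree on $B(x,r)$, then $\rho_g(x)=\rho_{g'}(x)$.
* **(R2)** For $a=\rho_g(x)$, we have $d(a,x)\le\min\{\ell,d(g,x)\}$ and $\operatorname{Cone}(a,x)=\operatorname{Cone}(g,x)$, and $a$ and $g$ agree on $\operatorname{Sh}(g,x)$.

Given such a system, put $M=100\ell$.

**Lemma 3.2.** *Let $x\in[g,b]$ and $a=\rho_g(x)$. Then $d(g,\cdot)-d(a,\cdot)$ is a nonnegative constant on $\{z:(b|z)_a\ge2\ell\}$. If $(b|c)_a\ge3\ell$, this set contains $B(c,d(a,c)-3\ell)$.*

*Proof.* If $(b|z)_a\ge2\ell$, then $(b|z)_x\ge r$. So $z\in\operatorname{Sh}(g,x)$ and (R2) applies. A point $z$ of the stated ball has $(c|z)_a\ge3\ell$, and (1) then gives $(b|z)_a\ge2\ell$. ∎

For a pair $(p,q)$, define the *tube*
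$$U=\{z:f(z)\le2\ell\}.$$
By (2), it lies within $3\ell$ of $[p,q]$.

**Lemma 3.3.**

(a) *For $z,z'\in U$ and any $a$,*
$$d(z,z')\le|t(z)-t(z')|+5\ell,\qquad (z|z')_a\ge\min\{t(z),t(z')\}-t(a)-3\ell .$$

(b) *Let $v$ be within $\ell$ of a vertex $x\in[a,c]$ with $d(x,a),d(x,c)\ge M/2$. If $a,c\in U$, then $v\in U$, and $t(v)$ lies between $t(a)$ and $t(c)$ and differs from each by more than $40\ell$. If $a$ or $c$ is outside $U$, then $f(v)<\max\{f(a),f(c)\}$.*

*Proof.* (a) We have $(z|q)_p=t(z)-f(z)$. So (1) gives $(z|z')_p\ge\min\{t(z),t(z')\}-2\ell-\delta$, which yields the first inequality. The second follows from the first and the bounds $d(a,z)\ge t(z)-t(a)$ and $d(a,z')\ge t(z')-t(a)$.

(b) Since $(a|c)_x=0$, some $e\in\{a,c\}$ has $(e|p)_x\le\delta$. By (1), either $f(x)\le2\delta$ or $(e|q)_x\le2\delta$. In the second case,
$$f(e)=f(x)+d(e,x)-(e|p)_x-(e|q)_x\ge f(x)+M/2-3\delta .$$
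Thus $f(v)\le\max\{2\ell,\,f(a)-\ell,\,f(c)-\ell\}$, which proves the assertions about $f$.

Now let $a,c\in U$, say with $t(a)\le t(c)$. By (a),
$$t(v)-t(a)\ge t(c)-t(a)-d(v,c)\ge d(a,x)-6\ell>40\ell .$$
In the same way, $t(c)-t(v)\ge d(x,c)-6\ell>40\ell$. ∎

## 4. Proof of Theorem A

Let $V=G$, with the word metric of a finite, ordered, symmetric generating set.

**Virtual roots.** The *type* of $(g,x)$ is the function
$$B(1,r)\to\mathbb Z,\qquad u\mapsto d(g,xu)-d(g,x).$$
There are finitely many types. For each type $\tau$, choose a shortest $v_\tau$ such that $(1,v_\tau)$ has type $\tau$. Let $\ell\ge r$ bound their lengths. If $(g,x)$ has type $\tau$, put $\rho_g(x)=xv_\tau^{-1}$. Then $(\rho_g(x),x)$ also has type $\tau$. Property (R1) is immediate, and (R2) follows from Lemma 3.1.

**Parents.** For $y\ne g$, put $\sigma_g(y)=ys$, where $s$ is the first generator with $d(g,ys)<d(g,y)$. If $d(g,y)>3M$, call $x=\sigma_g^{2M}(y)$ the *pivot* of $(g,y)$. It lies on a geodesic $[g,y]$, with $d(x,y)=2M$ and $d(g,x)>M$. Define
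$$\pi_g(y)=\begin{cases}g,& d(g,y)\le3M,\\ \rho_g(x),& d(g,y)>3M.\end{cases}$$
This is $G$-equivariant. In the second case, $a=\pi_g(y)$ satisfies
$$2M\le d(a,y)\le2M+\ell,\qquad 0<d(g,a)\le d(g,y)-2M+\ell. \tag{4}$$
In particular (P1) holds, and the steps are exactly the pairs at distance at most $3M$.

When $d(g,c)>3M$, the vertex $\pi_g(c)$ is determined by the restriction of $d(g,\cdot)$ to $B(c,5M/2)$, up to an additive constant. Lemma 3.2 therefore gives
$$a=\pi_g(b)\ne g,\quad d(a,c)>3M,\quad (b|c)_a\ge3\ell\quad\Longrightarrow\quad\pi_a(c)=\pi_g(c). \tag{5}$$

To prove (P2), we may assume $a\ne g$. If $b=\pi_a(c)\ne a$, then $d(a,c)>3M$ and $b$ is within $\ell$ of the pivot of $(a,c)$. So $(b|c)_a>M-\ell$, and (5) applies.

**The tube $U$ is a corridor.** Conditions (T1) and (T2) follow from Lemma 3.3(b).

For (T3), we may assume $a\ne p$ and $d(a,c)>3M$. Then $t(b)-t(a)\ge2M-\ell$ by (4), and $t(c)-t(a)>3M-5\ell$ by Lemma 3.3(a). The same lemma gives $(b|c)_a\ge3\ell$, so (5) applies.

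Condition (T4) is immediate for $i=0$. For $i\ge1$ and $j\ge i+2$, (4) gives $t(y_j)-t(y_i)\ge2(2M-\ell)>3M$.

**The rewriting system.** Propositions 2.2 and 2.3, with $P=1$, now give an FCRS. It has one letter $[s]$ for each $s\in G$ with $1\le d(1,s)\le3M$. Its rules are
$$[s][s']\ \longrightarrow\ \text{the word labelling }N'(1,ss'),$$
whenever the two sides differ.

Since $d(1,ss')\le6M$, (4) shows that each right side has at most three letters. The irreducible word for $g$ has at most $d(1,g)$ letters, and its subwords are irreducible. Hence irreducible words are uniform quasigeodesics. ∎

## 5. One peripheral subgroup

**Theorem 5.1.** *Let $G$ be finitely generated and hyperbolic relative to one infinite torsion-free subgroup $P$. If $P$ has an FCRS, then so does $G$.*

We repeat the construction on a graph with vertex set $G/P$. This graph is not locally finite. To keep the number of rules finite, chains must stop wherever geodesics turn through a large angle.

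### 5.1 Angles

A graph is *fine* if each edge lies in finitely many circuits of each length. By Bowditch's definition of relative hyperbolicity [Bo], which is equivalent to the other standard definitions [Hr], $G$ acts on a connected fine hyperbolic graph with finitely many orbits of edges and finite edge stabilizers. The infinite vertex stabilizers are the conjugates of $P$.

We may take the vertex set to be $V=G/P$. To do so, attach finitely many orbits of edges so that $G/P$ spans a connected subgraph, and remove the other vertices, which have finite valence. These operations preserve fineness and hyperbolicity [MW, §2.1]. We take the graph to be simple. The stabilizer of two distinct vertices is finite [MW, Lemma 2.2], and hence trivial because $P$ is torsion-free.

Thus $P$ acts freely, with finitely many orbits, on the neighbours of the base vertex. Choose a $P$-invariant metric with finite balls on these neighbours, and transport it to the neighbours of every vertex.

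For $a\ne v$, let $E_v(a)$ be the set of neighbours of $v$ that are closer to $a$ than $v$ is. For $a,b\ne v$, put
$$\angle_v(a,b)=\operatorname{diam}\big(E_v(a)\cup E_v(b)\big),$$
measured in the chosen metric. Angles at $v$ satisfy the triangle inequality. The following property of fine hyperbolic graphs is well known.

**Lemma 5.2.** *There is $\theta\geq 1$ such that $\angle_v(a,b)\le\theta$ whenever some geodesic $[a,b]$ avoids $v$.*

*Proof.* By fineness and the finiteness of the number of edge orbits, it suffices to join any $u\in E_v(a)$ to any $u'\in E_v(b)$ by a path of uniformly bounded length avoiding $v$. Take geodesics from $v$ to $a$ and $b$ through $u$ and $u'$.

If $(a|b)_v\ge r$, follow them to distance $r$. The two points reached are at most $4\delta<2r$ apart, so a geodesic joining them avoids $v$. If $a,b\in B(v,2r)$, follow them to their ends and use $[a,b]$.

If $[a,b]$ misses $B(v,2r)$, the first case applies by (2). Otherwise cut $[a,b]$ at its first and last vertices in that ball. Each of the at most three pieces falls under one of the two cases. ∎

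In particular, $E_v(a)$ is finite, and $\angle_v(a,b)>\theta$ forces $v$ to lie on every geodesic from $a$ to $b$. We will also use this consequence:

**(Cut)** *If $\angle_v(g,y)>2\theta$, then $g$ and $v$ agree on $\{z:d(z,y)<d(v,y)\}$, and $E_z(g)=E_z(v)$ for every $z$ in this set.*

Indeed, $[z,y]$ avoids $v$, so $\angle_v(g,z)>\theta$. Hence every geodesic from $g$ to $z$ passes through $v$.

### 5.2 Virtual roots

For $g\neq x$, let $C(g,x)$ consist of $x$ and all $w\in B(x,r)\setminus\{x\}$ such that
$$\angle_x(g,w)\le\theta\quad\text{and}\quad\angle_v(x,w)\le3\theta\ \text{ for all }v\ne x,w.$$
This set depends only on $x$ and $E_x(g)$. It is finite, because there are finitely many choices for each successive edge of a geodesic $[x,w]$.

**Lemma 5.3.** *$C(g,x)$ is a gate for $(g,x)$.*

*Proof.* Let $z\in\operatorname{Sh}(g,x)$, with $y$ as in the definition of the shadow. Let $w$ be a vertex of a geodesic $\gamma=[g,z]$ nearest to $x$. By (3), $d(x,w)\le r$. We may assume $w\ne x$. Then $\gamma$ avoids $x$, so $\angle_x(g,w)\le\theta$.

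Suppose $\angle_v(x,w)>\theta$. Then $d(x,v)<d(x,w)$, so $v\notin\gamma$. Hence $\angle_v(g,w)$ and $\angle_v(z,w)$ are at most $\theta$. If $v\notin[g,x]$, it follows that $\angle_v(x,w)\le2\theta$.

Otherwise $v\notin[x,y]$. Also $v\notin[y,z]$, since that geodesic either has no interior vertices or stays at distance at least $r$ from $x$. Comparing $x,y,z,w$ in turn gives $\angle_v(x,w)\le3\theta$. ∎

The group $G$ acts freely on pairs $(x,E)$, where $E$ is a finite nonempty set of neighbours of $x$. This is because a stabilizer is finite and lies in a conjugate of $P$. We can therefore choose $\sigma_g(y)\in E_y(g)$ equivariantly, as a function of $(y,E_y(g))$. Pivots are then defined as in Section 4.

The *type* of $(g,x)$ is now the triple
$$\big(x,\ E_x(g),\ (d(g,\cdot)-d(g,x))|_{C(g,x)}\big).$$
The group acts freely on types, with finitely many orbits. For each orbit choose a pair $(g_0,x_0)$ whose type lies in it, with $d(g_0,x_0)$ least. If $h\in G$ carries the type of $(g_0,x_0)$ to that of $(g,x)$, put $\rho_g(x)=hg_0$.

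Choose an integer $\ell\ge\max\{r,\theta\}$ bounding all the numbers $d(g_0,x_0)$ and $\angle_v(g_0,x_0)$. Property (R1) is immediate, and (R2) follows from Lemmas 3.1 and 5.3. In addition:

* **(R3)** For $a=\rho_g(x)$, we have $a\neq x$, $\angle_v(a,x)\le\ell$ for all $v\ne a,x$, and $E_v(a)=E_v(g)$ for all $v\in\operatorname{Cone}(g,x)$.

The last assertion holds because the shadow contains $B(v,1)$. As before, put $M=100\ell$.

### 5.3 Parents

A *corner* of $(g,y)$ is a vertex $v\ne g,y$ with $\angle_v(g,y)>M$. Corners lie on every geodesic $[g,y]$. A corner $v$ is

* *sharp* if $d(v,y)\le3M$ and either $\angle_v(g,y)>3M$, or both $\angle_v(g,y)>2M$ and $d(v,y)\ge3M/2$;
* *central* if $|d(v,y)-2M|\le M/4$.

Define $\pi_g(y)$ by the first applicable clause:

* **(i)** the sharp corner nearest to $y$, if there is a sharp corner;
* **(ii)** $g$, if $d(g,y)\le3M$;
* **(iii)** the central corner nearest to $y$, if there is a central corner;
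* **(iv)** $\rho_g(x)$, where $x$ is the pivot of $(g,y)$.

This definition is equivariant, and (4) holds in case (iv). So $\pi_g$ moves each $y\ne g$ closer to $g$, and takes the value $g$ only in case (ii). The definition is local in the following sense.

**(Loc)** *Suppose $d(a,c),d(g,c)>3M$. Then $\pi_a(c)=\pi_g(c)$ if $a$ and $g$ agree on $B(c,3M+1)$. If neither $(a,c)$ nor $(g,c)$ has a sharp corner, agreement on $B(c,5M/2)$ suffices.*

**Lemma 5.4.** *If $\angle_a(g,c)>2\theta$, then $\pi_a(c)\in\{a,\pi_g(c)\}$.*

*Proof.* By (Cut), the corners of $(a,c)$ are exactly the corners of $(g,c)$ that are closer to $c$ than $a$ is, and their angles are the same. This proves the claim if $(a,c)$ has a sharp corner. If it has none and $d(a,c)\le3M$, then $\pi_a(c)=a$. In the remaining case $(g,c)$ has no sharp corner either, and (Cut) and (Loc) apply. ∎

**Proof of (P1).** Let $a=\pi_g(y)\ne g$. Then $d(a,y)\le3M$, so we must show that $(a,y)$ has no sharp corner. In cases (i) and (iii) this follows from (Cut).

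In case (iv), $[a,x]\cup[x,y]$ is a geodesic. At vertices of $[x,y]$, the angles of $(a,y)$ and $(g,y)$ are equal by (R3). At its other interior vertices, the angle of $(a,y)$ is at most $\ell+\theta$. So there is no sharp corner.

**Proof of (P2).** Let $a=\pi_g(b)\neq g$ and $b=\pi_a(c)\ne a$.

Suppose first that $a$ is a corner of $(g,b)$. Since $d(b,c)<d(a,c)$, the geodesic $[b,c]$ avoids $a$. Thus $\angle_a(g,c)>M-\theta$, and Lemma 5.4 applies.

Now suppose $a=\rho_g(x)$ comes from (iv). If $b$ is a sharp corner of $(a,c)$, then $a,x,b,c$ lie in that order on a geodesic. By (R2), so do $g,x,b,c$. By (R3), the angles of $(a,c)$ and $(g,c)$ are equal along $[b,c]$. Hence $b$ is also the sharp corner of $(g,c)$ nearest to $c$.

Otherwise $b$ is within $\ell$ of some $x'\in[a,c]$ with $d(x',c)\ge7M/4$. Since $d(a,b)\ge2M$, we get
$$d(a,c)\ge15M/4-\ell,\qquad (b|c)_a\ge2M-2\ell.$$
By Lemma 3.2, $d(g,c)\ge d(a,c)$, and $a$ and $g$ agree on $B(c,3M+1)$. Now (Loc) gives $\pi_g(c)=b$.

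**Finiteness.** A step has length at most $3M$, and all its angles are at most $3M$. So there are finitely many orbits of steps.

If $(a,b,c)$ is a chain with $a\ne b\ne c$ and $\angle_b(a,c)>3M$, then $b$ is a sharp corner of $(a,c)$. By (Cut), it is the one nearest to $c$. Such a chain is therefore irreducible. The chains with $\angle_b(a,c)\le 3M$ fall into finitely many orbits.

By Propositions 2.2 and 2.3, it remains only to construct corridors.

### 5.4 Corridors

Fix $p,q$, a geodesic $\Gamma=[p,q]$, and the tube $U$. Call $z\in U$ *tame* if every $v\in B(z,20\ell)$ satisfies:

* $v\ne p,q$ and $\angle_v(p,q)\le M+4\ell$;
* if $v\ne z$, then $\min\{\angle_v(z,p),\angle_v(z,q)\}\le4\ell$.

Let $Y\subset U$ be the union of $\Gamma$ and the set of tame vertices.

Say that $z\in U$ is *clear of* a vertex $v\ne z$ if $z\in\Gamma$ or $d(z,v)>20\ell$. Call $v\ne p,q$ a *wall* if $\angle_v(p,q)>M+4\ell$. A wall lies on $\Gamma$ and is more than $20\ell$ from every tame vertex. So every other vertex of $Y$ is clear of it.

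**Lemma 5.5.**

(a) *Let $z\in U$ be clear of $v$. If $t(z)<t(v)$, then $v\ne p$ and $\angle_v(z,p)\le2\theta$. If $t(z)>t(v)$, then $v\ne q$ and $\angle_v(z,q)\le2\theta$. If $v\notin\Gamma$, both bounds hold. If $v\in\Gamma$, then $t(z)\ne t(v)$.*

(b) *For $z\in Y$ and $v\ne z$, some $e\in\{p,q\}\setminus\{v\}$ has $\angle_v(z,e)\le4\ell$.*

(c) *If $a,c\in Y$, then every sharp corner $v$ of $(a,c)$ is a wall, and $t(v)$ lies strictly between $t(a)$ and $t(c)$.*

(d) *If $a,c\in U$ and $z=\pi_a(c)$ comes from* (iv), *then $z$ is tame.*

*Proof.* (a) Let $\bar z\in\Gamma$ be nearest to $z$. The geodesic $[z,\bar z]$ has length at most $3\ell$ and avoids $v$. If $v\in\Gamma$, then $t(z)-t(v)$ and $t(\bar z)-t(v)$ are nonzero and have the same sign. Apply Lemma 5.2 to $[z,\bar z]$ and to the appropriate part of $\Gamma$.

(b) Use (a) if $z$ is clear of $v$, and tameness otherwise.

(c) By (b), there are $e,e'\in\{p,q\}\setminus\{v\}$ with $\angle_v(e,e')>2M-8\ell$. Hence $e\ne e'$ and $v$ is a wall. If $t(a)$ and $t(c)$ were on the same side of $t(v)$, then (a) would give $\angle_v(a,c)\le4\theta$.

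(d) Let $x$ be the pivot, and let $v\in B(z,20\ell)$. By Lemma 3.3(b), $z\in U$, and $t(v)$ lies between $t(a)$ and $t(c)$ and differs from each by more than $20\ell$. So $a$ and $c$ are clear of $v$. By (a), $v\neq p,q$, and at $v$ one of $a,c$ makes angle at most $2\theta$ with $p$, and the other with $q$.

Since $d(v,x)\le21\ell<M/4$ and $(a,c)$ has no central corner, $\angle_v(a,c)\le M$. Thus $\angle_v(p,q)\le M+4\ell$.

Finally let $v\ne z$. If $v=x$, then $E_v(z)=E_v(a)$. Otherwise $v$ misses one of $[a,x]$ and $[x,c]$. In either case (R3) gives $\angle_v(z,e)\le\ell+\theta$ for some $e\in\{a,c\}$. So $z$ makes angle at most $\ell+3\theta\le4\ell$ with $p$ or $q$. ∎

**Proof of (T1).** In case (iv), use Lemmas 3.3(b) and 5.5(d). Otherwise $v\notin Y$ is a corner of $(a,c)$. Since $v\notin\Gamma$, we have $\angle_v(p,q)\le\theta$. Some $e\in\{a,c\}$ has $\angle_v(e,p)>M/2$, and then $\angle_v(e,q)>M/2-\theta$. By Lemma 5.5(b), $e\notin Y$. Moreover $v$ lies on both $[e,p]$ and $[e,q]$, so $f(e)=f(v)+d(e,v)>f(v)$.

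**Proof of (T2).** Use Lemma 5.5(c) in case (i), and Lemma 3.3(b) in cases (iii) and (iv).

**Lemma 5.6.** *Let $b\in Y$ and $a=\pi_p(b)\ne p$. If $a$ is a corner of $(p,b)$, then $\angle_a(p,q)>M-4\ell$. In all cases, $E_v(a)=E_v(p)$ for every wall $v$ with $t(v)>t(a)$.*

*Proof.* If $a$ is a corner, Lemma 5.5(b) forces $a\neq q$ and $\angle_a(b,q)\le4\ell$. This gives the first claim. Then $a\in\Gamma$, and the second claim follows from (Cut).

Otherwise $a$ comes from (iv), so it is tame. Lemma 3.3(a) gives $t(v)-t(a)>15\ell$. Together with (4), it then gives $(b|v)_a>12\ell$. By Lemma 3.2, $a$ and $p$ agree on $B(v,1)$. ∎

**Proof of (T3).** We may assume $a\ne p$.

Suppose $a$ is a corner of $(p,b)$. If $c$ is clear of $a$, then $\angle_a(c,q)\le2\theta$. Lemma 5.6 gives $\angle_a(p,c)>2\theta$, so Lemma 5.4 applies. If $c$ is not clear of $a$, then $c$ is tame and $d(a,c)\le20\ell$. A sharp corner of $(a,c)$ would be a wall within $20\ell$ of $c$, which is impossible. So $\pi_a(c)=a$.

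Suppose instead that $a$ comes from (iv), so that $a$ is tame. By Lemmas 5.5(c) and 5.6, the sharp corners of $(a,c)$ are exactly the sharp corners $v$ of $(p,c)$ with $t(v)>t(a)$. Every corner $v$ of $(p,c)$ satisfies $d(v,c)=t(c)-t(v)$. So if $(a,c)$ has a sharp corner, then $\pi_a(c)=\pi_p(c)$.

We may now assume that $(a,c)$ has no sharp corner and that $d(a,c)>3M$. A sharp corner $v$ of $(p,c)$ would be a wall with $t(v)\le t(a)$. By tameness and Lemma 3.3(a), we would have $t(a)-t(v)>15\ell$, and so
$$d(v,c)=t(c)-t(v)>t(c)-t(a)+15\ell>d(a,c)>3M.$$
This is impossible, so $(p,c)$ has no sharp corner. As in Section 4, (4) and Lemma 3.3(a) give $(b|c)_a\ge3\ell$. Lemma 3.2 and (Loc) now give $\pi_a(c)=\pi_p(c)$.

**Proof of (T4).** The case $i=0$ is immediate, so let $i\ge1$. Put $c=y_j$, $b=y_{j-1}$ and $a=y_{j-2}$. None of these equals $p$.

If $b$ is a sharp corner of $(p,c)$, then it is a wall. By Lemma 5.6 it is also a sharp corner of $(y_i,c)$, so $(y_i,c)$ is not a step.

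Otherwise $(p,c)$ has no sharp corner, and $t(c)-t(b)\ge7M/4$. Since $t(y_i)\le t(a)$, it suffices to prove $t(c)-t(a)>3M$. This is clear if $t(b)-t(a)\ge3M/2$.

If $t(b)-t(a)<3M/2$, then $a$ is a sharp corner of $(p,b)$ with $d(a,b)<3M/2$. Hence $\angle_a(p,b)>3M$ and $a$ is a wall. Lemma 5.5(a) gives $\angle_a(b,c)\le4\theta$, so $\angle_a(p,c)>2M$. Thus $a$ is a corner of $(p,c)$, with $d(a,c)=t(c)-t(a)\ge7M/4$. Since it is not sharp, $t(c)-t(a)>3M$.

This completes the proof of Theorem 5.1. ∎

## 6. Several peripheral subgroups

We reduce Theorem B to Theorem 5.1 using two theorems of Osin. Call an element *loxodromic* if it has infinite order and is not conjugate into a peripheral subgroup. A subgroup that is not virtually cyclic, contains a loxodromic element, and normalizes no nontrivial finite subgroup is *suitable* in Osin's sense [AMO, Lemma 3.3 and Proposition 3.4].

* **(O1)** [Os1, Theorem 2.5]. Let a group be hyperbolic relative to $\mathcal H\cup\{K\}$, and let $\iota$ embed $K$ in a member of $\mathcal H$. Then the HNN extension along $\iota$ is hyperbolic relative to $\mathcal H$.
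* **(O2)** [Os1, Theorem 2.4]. Let $\widehat G$ be hyperbolic relative to $\mathcal H$, let $S$ be a suitable subgroup, and let $x_1,\dots,x_n\in\widehat G$. Then there are $w_1,\dots,w_n\in S$ such that the members of $\mathcal H$ embed in $\widehat G/\langle\!\langle x_1w_1,\dots,x_nw_n\rangle\!\rangle$, and this quotient is hyperbolic relative to their images.

The explicit form of the relators in (O2) comes from the proof of that theorem in [Os1, §8].

**Lemma 6.1.** *Let $G$ be finitely generated and hyperbolic relative to infinite proper torsion-free subgroups $P_1,\dots,P_k$, with $k\ge1$. For every $m\ge0$, the group $G$ is hyperbolic relative to a single subgroup isomorphic to $Q=P_1*\dots*P_k*F_m$.*

*Proof.* The free product $G*Q$ is hyperbolic relative to $\{P_1,\dots,P_k,Q\}$. Adjoin stable letters $x_1,\dots,x_k$ conjugating each $P_i\le G$ to its copy in $Q$. By (O1), the resulting group $\widehat G$ is hyperbolic relative to $Q$. Eliminating the copies of the $P_i$ from its presentation gives
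$$\widehat G=G*F(x_1,\dots,x_{k+m}),$$
where $x_{k+1},\dots,x_{k+m}$ is a basis of $F_m$.

We check that $G$ is suitable in $\widehat G$.

The subgroup $P_1$ is infinite, proper and malnormal in $G$, since it is torsion-free and peripheral subgroups are almost malnormal. So $G$ is not virtually cyclic.

The group $G$ contains an element that is loxodromic relative to the $P_i$ [Os2, Corollary 4.5]. Now $\widehat G$ splits as a graph of groups with vertex groups $G,Q$ and edge groups $1,P_1,\dots,P_k$. An element of $G$ that is conjugate into $Q$ fixes an edge at the vertex of $G$ in the Bass–Serre tree, so it is conjugate in $G$ into some $P_i$. Hence the loxodromic element remains loxodromic in $\widehat G$.

A finite subgroup of the free product $\widehat G$ that is normalized by $G$ lies in $G$. Each of its elements centralizes a finite-index subgroup of $P_1$. It therefore lies in $P_1$ by malnormality, and so is trivial.

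Apply (O2) with $S=G$ to $x_1,\dots,x_{k+m}$. The relations $x_iw_i=1$, with $w_i\in G$, simply eliminate the free generators. So the quotient is $G$, and it is hyperbolic relative to an embedded copy of $Q$. ∎

**Proof of Theorem B.** Discard the trivial peripheral subgroups. If none remain, apply Theorem A. Otherwise choose $m_i$ so that $P_i*F_{m_i}$ has an FCRS, and put $m=\sum m_i$. The disjoint union of these systems is an FCRS for the torsion-free group $Q=P_1*\dots*P_k*F_m$. Now apply Lemma 6.1 and Theorem 5.1. ∎

**Proof of Corollary C.** Polycyclic groups have an FCRS, and the property passes to finite-index overgroups [GS].

1. A limit group is either free abelian of finite rank, or hyperbolic relative to finitely many proper free abelian subgroups of finite rank [Da]. In the second case apply Theorem B.

2. The manifold groups are hyperbolic relative to their cusp subgroups, which are finitely generated, torsion-free and virtually nilpotent [Fa]. So Theorem B applies. By Selberg's lemma, each of the lattices has a finite-index subgroup of this kind.

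3. A group commensurable with $G$ has a finite-index subgroup isomorphic to a torsion-free finite-index subgroup $H\le G$. The group $H$ is hyperbolic relative to finitely many infinite subgroups $H\cap gP_ig^{-1}$, where the $P_i$ are the peripheral subgroups of $G$ [Hr, Theorem 9.1]. These are proper, because an infinite proper almost malnormal subgroup has infinite index. They stably have an FCRS by [PW]. Theorem B gives an FCRS for $H$, and hence for the original group. ∎

## References

[Ag] I. Agol, The virtual Haken conjecture, *Doc. Math.* 18 (2013).

[AMO] G. Arzhantseva, A. Minasyan, D. Osin, The SQ-universality and residual properties of relatively hyperbolic groups, *J. Algebra* 315 (2007).

[BHS] M. Brittenham, S. Hermiller, T. Susse, Geometry of the word problem for 3-manifold groups, arXiv:1609.06253.

[Bo] B. H. Bowditch, Relatively hyperbolic groups, *Internat. J. Algebra Comput.* 22 (2012).

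[Ca] J. W. Cannon, The combinatorial structure of cocompact discrete hyperbolic groups, *Geom. Dedicata* 16 (1984).

[Da] F. Dahmani, Combination of convergence groups, *Geom. Topol.* 7 (2003).

[DDM] V. Diekert, A. J. Duncan, A. Miasnikov, Geodesic rewriting systems and pregroups, in *Combinatorial and Geometric Group Theory*, Birkhäuser, 2010; arXiv:0906.2223.

[Fa] B. Farb, Relatively hyperbolic groups, *Geom. Funct. Anal.* 8 (1998).

[GL] R. D. Gray, M. Linton, Finite complete rewriting systems for graphs of free groups with applications to free-by-cyclic, one-relator, and three-manifold groups, arXiv:2607.07496 (2026).

[GS] J. R. J. Groves, G. C. Smith, Soluble groups with a finite rewriting system, *Proc. Edinburgh Math. Soc.* 36 (1993).

[He] S. Hermiller, Rewriting systems for Coxeter groups, *J. Pure Appl. Algebra* 92 (1994).

[Hr] G. C. Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, *Algebr. Geom. Topol.* 10 (2010).

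[HS] S. Hermiller, M. Shapiro, Rewriting systems and geometric three-manifolds, *Geom. Dedicata* 76 (1999).

[LC] P. Le Chenadec, *Canonical Forms in Finitely Presented Algebras*, Pitman, 1986.

[MW] E. Martínez-Pedroza, D. T. Wise, Relative quasiconvexity using fine hyperbolic graphs, *Algebr. Geom. Topol.* 11 (2011); arXiv:1009.3532.

[Os1] D. Osin, Small cancellations over relatively hyperbolic groups and embedding theorems, *Ann. of Math.* 172 (2010); arXiv:math/0411039.

[Os2] D. Osin, Elementary subgroups of relatively hyperbolic groups and bounded generation, *Internat. J. Algebra Comput.* 16 (2006).

[PW] S. J. Pride, J. Wang, Subgroups of finite index in groups with finite complete rewriting systems, *Proc. Edinburgh Math. Soc.* 43 (2000).

[WW] K. B. Wong, P. C. Wong, On finite complete rewriting systems and large subsemigroups, arXiv:1005.0882.
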